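\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Sha}{Sha}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
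\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}

\begin{document}
\title{Zero-cycles on CM abelian varieties: the local-to-global principle over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Conjecture (E) predicts that a family of local zero-cycles comes from a global one, after completion, as soon as it is orthogonal to the Brauer group. Assuming finiteness of Tate--Shafarevich groups, we prove its $p$-primary part for every CM abelian variety, and for every variety geometrically dominated by a product of such varieties and of curves with CM Jacobians. The result holds over all finite extensions of the ground field, for all $p$ outside a finite set that does not depend on the extension. There is no condition on the reduction type at $p$. For a product of CM elliptic curves, only $2$ and the primes dividing the CM discriminants are excluded.
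\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective geometrically connected variety over a number field $k$, and let $p$ be an odd prime. Write $\widehat M=\varprojlim_n M/p^n$ for an abelian group $M$. Evaluating Brauer classes on local zero-cycles and adding the invariants gives a complex
\begin{equation}\label{E}
\widehat{\CH_0(X)}\xrightarrow{\ \Delta\ }\prod_{v\nmid\infty}\widehat{\CH_0(X_{k_v})}\longrightarrow\Hom(\Br(X)\{p\},\Q/\Z).
\end{equation}
The $p$-primary part of Conjecture (E), due to Colliot-Th\'el\`ene--Sansuc and Kato--Saito, says that \eqref{E} is exact; see \cite{CT95,Wit}. For curves this follows from finiteness of the Tate--Shafarevich group of the Jacobian \cite{CT99}. Harpaz and Wittenberg \cite{HW} showed that the conjecture is compatible with fibrations into rationally connected varieties.

For a product of two curves, the known argument from finiteness of $\Sha$ accounts only for the degree and the Albanese image of a cycle. It leaves open the complex
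\begin{equation}\label{F}
\widehat{F^2(X)}\xrightarrow{\ \Delta\ }\prod_{v\nmid\infty}\widehat{F^2(X_{k_v})}\longrightarrow\Hom(\Br(X)\{p\},\Q/\Z),
\end{equation}
where $F^2$ is the Albanese kernel. Its middle term often vanishes when $k$ is unramified at $p$ \cite{GH}. The difficulty lies in fields ramified above $p$, where this term can be arbitrarily large and global cycles have to be constructed.

Such cycles were found by Gazaki and Koutsianas \cite{GK} and by Wills \cite{Wills}. They take $X=E\times E$, with $E$ having complex multiplication by a field $K$ of class number one, and a split prime $p=\pi\bar\pi$ at which $E$ is anomalous. Starting from a suitable point of $E(K)$, Wills proves exactness of \eqref{F} over infinitely many quadratic extensions of $K(E[\pi])$, with middle term $(\Z/p)^2$. These arguments compute the local groups by the Galois symbol. At supersingular places that symbol need not be injective \cite{Hir}.

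We treat all number fields, all reduction types and all dimensions. An abelian variety is called \emph{CM} if it has complex multiplication over $\Qbar$.

\begin{theorem}[cf. Theorem \ref{main}]\label{general}
Let $X$ be a smooth projective geometrically connected variety over a number field $k_0$. Suppose that $X_{\Qbar}$ is rationally dominated by a product of CM abelian varieties and curves with CM Jacobians. Then there is an even integer $N\geq2$ with the following property. If $p\nmid N$, and $\Sha\{p\}$ is finite for CM abelian varieties over number fields, then \eqref{E} is exact for $X_k$ for every finite extension $k/k_0$.
\end{theorem}

Besides CM abelian varieties, their torsors and their Kummer varieties, this covers smooth diagonal hypersurfaces of any degree and dimension \cite{SK}, and K3 surfaces of geometric Picard number $20$ \cite{Shi}. For elliptic curves the statement is explicit.

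\begin{theorem}\label{elliptic}
Let $E_1,\dots,E_n$ be elliptic curves over a number field $k$, with geometric complex multiplication by orders of discriminants $D_1,\dots,D_n$. Let $p\nmid 2D_1\cdots D_n$, and assume that $\Sha(E_i/L)\{p\}$ is finite for all $i$ and all finite $L/k$. Then \eqref{E} and \eqref{F} are exact for $E_1\times\dots\times E_n$.
\end{theorem}

Unlike the results of \cite{GK,Wills}, these theorems are conditional, and we prove nothing at the excluded primes. Over global function fields, Scavia and Suzuki \cite{SS} have obtained a result with the same uniformity in constant field extensions. It applies to varieties with liftable models and assumes the Tate conjecture for surfaces. Over number fields, Colliot-Th\'el\`ene, Scavia and Skorobogatov \cite{CSS} use finiteness of $\Sha$ to find zero-cycles of degree one on general surfaces $y^2=f_1(x_1)f_2(x_2)$.

We argue dually. Call a character of the local groups a \emph{reciprocity law} if it kills all global cycles. We must show that every such law comes from a Brauer class. The first step is local and unconditional: norm maps on the Somekawa groups are surjective modulo $p$, even in wildly ramified extensions (Theorem \ref{norms}). A law can therefore be studied over any larger number field, in particular over one stable under complex conjugation. Over such a field we find an anticyclotomic twist whose Selmer groups have prescribed generators. We then vary the twist so that the Selmer groups stay fixed while the corresponding points move to first order. The only constraints on this motion come from Brauer classes, and this identifies the law.

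Producing points from a small Selmer group is Swinnerton-Dyer's method; see \cite{HS}. Dihedral twists are used as in Mazur--Rubin \cite{MR}, and inert primes as in Howard \cite{How}. Changing a second-order invariant while fixing the Selmer group is in the spirit of Morgan's variation of the Cassels--Tate pairing \cite{Mor}.

Section \ref{reduction} reduces both theorems to a statement about Somekawa $K$-groups. Section \ref{local} contains the local results, and Section \ref{global} constructs the global symbols. Section \ref{end} classifies reciprocity laws and completes the proof.

\subsection{Notation}
\begin{itemize}
\item The prime $p$ is odd. All places are finite, and $M\{p\}$ is the $p$-primary torsion of $M$.
\item $G_F$ is the absolute Galois group of a field $F$, and $\delta$ denotes a Kummer map.
\item Number fields lie in $\mathbb C$, and $\tau$ is complex conjugation. If $\tau k=k$, we put $k^+=k\cap\mathbb R$, and $c^\tau(g)=c(\tau g\tau)$ for a function $c$ on $G_k$.
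\end{itemize}

\section{Reduction to Somekawa $K$-groups}\label{reduction}

\subsection{Symbols and Brauer classes}

Let $A_1,\dots,A_r$ be abelian varieties over a field $F$ of characteristic zero. The Somekawa group $K(F;A_1,\dots,A_r)$ \cite{Som} is generated by multilinear symbols $\{x_1,\dots,x_r\}_{L/F}$, where $L/F$ is finite and $x_i\in A_i(L)$. The relations are the projection formula and Weil reciprocity. The latter says that
\[
\sum_z \operatorname{ord}_z(h)\,\{a_1(z),\dots,a_r(z)\}_{F(z)/F}=0
\]
for a smooth projective curve $C$, a function $h\in F(C)^\times$ and morphisms $a_i:C\to A_i$. These groups have base change maps and norm maps $N_{L/F}$. We write $K_r(F;A)$ when all $A_i$ equal $A$. Thus $K_1(F;A)=A(F)$, and we set $K_0(F;A)=\Z$.

Let $C_1,\dots,C_n$ be pointed curves with Jacobians $J_i$. Raskind and Spiess \cite[Corollary 2.4.1]{RS} give a natural decomposition
\begin{equation}\label{RS}
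\CH_0(C_1\times\dots\times C_n)=\Z\oplus\bigoplus_{r\geq1}\ \bigoplus_{i_1<\dots<i_r}K(F;J_{i_1},\dots,J_{i_r}),
\end{equation}
in which $F^2$ is the sum of the terms with $r\geq2$.

For an abelian variety $A$, put $\cB=\Hom(T_pA\otimes T_pA,\mu_{p^\infty})$. If $F$ is a local field and $\phi\in\cB^{G_F}$ is killed by $p^n$, we obtain a character of $K_2(F;A)$,
\[
\ell_\phi\{x,y\}_{L/F}=\inv_L\phi_*(\delta x\cup\delta y),\qquad \delta:A(L)\to H^1(L,A[p^n]).
\]
It is evaluation of the Brauer class $\phi_*(t_1\cup t_2)$ on $A\times A$, where $t_i$ is the class of the torsor $[p^n]$ on the $i$-th factor.

For $A$ over a number field $k$, consider the complexes
\begin{equation}\label{K}
\widehat{K_r(k;A)}\xrightarrow{\ \Delta\ }\prod_v\widehat{K_r(k_v;A)}\longrightarrow\Hom(B_r,\Q/\Z),
\end{equation}
with $B_0=\Br(k)\{p\}$, $B_1=H^1(k,A^\vee)\{p\}$, $B_2=\cB^{G_k}$, and $B_r=0$ for $r\geq3$. In each case an element of $B_r$ acts by evaluation of a Brauer class on $A^r$. So, for a pointed curve $C$ with a homomorphism $J\to A$ from its Jacobian, the map $\CH_0(C^r)\to K_r(-;A)$ sends Brauer-orthogonal families to $B_r$-orthogonal families. The same holds for products of different curves.

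\begin{definition}
The odd prime $p$ is \emph{unramified for} a CM abelian variety $A$ if $A_{\Qbar}$ has an isogeny of degree prime to $p$ to a product of simple abelian varieties whose endomorphism rings are the maximal orders of CM fields unramified at $p$.
\end{definition}

This excludes finitely many primes and depends only on $A_{\Qbar}$.

\begin{theorem}\label{main}
Let $A$ be a CM abelian variety over a number field $k$, with all endomorphisms defined over $k$. Let $p$ be unramified for $A$, and assume that $\Sha(A/L)\{p\}$ is finite for every finite $L/k$. Then \eqref{K} is exact for all $r\geq0$.
\end{theorem}

The case $r=0$ is class field theory, and $r=1$ is the Cassels--Tate sequence \cite[I, \S6]{Milne}. The other cases are proved in Section \ref{end}.

\subsection{From symbols to zero-cycles}

\begin{lemma}\label{primetop}
If one of \eqref{E}, \eqref{F}, \eqref{K} is exact over an extension $k'/k$ of degree prime to $p$, then it is exact over $k$.
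\end{lemma}
\begin{proof}
An orthogonal family stays orthogonal over $k'$, since base change is adjoint to corestriction. If it comes from $z'$ over $k'$, then it comes from $N_{k'/k}z'/[k':k]$ over $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{elliptic}, given Theorem \ref{main}]
The prime $p$ is unramified for $A=\prod E_i$. After adjoining the CM fields, Galois acts on each $\Hom(E_i,E_j)$ through roots of unity of one of these fields. So all endomorphisms of $A$ are defined over an extension of degree prime to $p$, to which we pass by Lemma \ref{primetop}. Each term of \eqref{RS} is a direct summand of some $K_r(-;A)$, and Theorem \ref{main} applies to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}, given Theorem \ref{main}]
Choose a finite extension $k_1/k_0$ over which we have:
\begin{itemize}
\item a dominant map $Y\dashrightarrow X$, with $Y$ a product of CM abelian varieties and pointed curves with CM Jacobians;
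\item a CM abelian variety $A\neq0$, with all endomorphisms defined, having these abelian varieties and Jacobians as direct factors;
\item a pointed curve $C$ with Jacobian $J$, and homomorphisms $u:J\to A$ and $u':A\to J$ with $uu'=[n]$ for some $n\geq1$.
\end{itemize}
The rational Chow motive of an abelian variety is the sum of the symmetric powers of its $h_1$ \cite{Kun}. Moreover $h_1(A)$ is the summand of $h_1(C)$ defined by $u'u/n$ \cite{Sch}. Hence $h(Y)$ is a summand of a finite sum of motives $h_1(A)^{\otimes r_j}$. A multisection of $Y\dashrightarrow X$ splits the map on $\CH_0$ up to its degree.

Clearing denominators gives an integer $N\geq1$ and correspondences $\alpha_j,\beta_j$ such that, over every field $F\supset k_1$, the composites
\[
\CH_0(X_F)\xrightarrow{\alpha_j}\CH_0(C_F^{r_j})\xrightarrow{u}K_{r_j}(F;A)\xrightarrow{u'}\CH_0(C_F^{r_j})\xrightarrow{\beta_j}\CH_0(X_F)
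\]
add up to multiplication by $N$. Let $p\nmid2N[k_1:k_0]$ be unramified for $A$. For any finite $k/k_0$, some factor of $k\otimes_{k_0}k_1$ has degree prime to $p$ over $k$, so we may assume $k\supset k_1$.

Correspondences act adjointly on zero-cycles and Brauer groups. If $z$ is a Brauer-orthogonal family on $X_k$, each $u\alpha_jz$ is therefore global by Theorem \ref{main}. Hence $Nz$ is global, and so is $z$. It remains to enlarge $N$ to include the finitely many excluded primes.
\end{proof}

\section{The local groups at $p$}\label{local}

If $A$ has good reduction over a local field of residue characteristic different from $p$, then $K_r(-;A)/p=0$ for $r\geq2$ \cite[Theorem 3.5]{RS}. In \S\S\ref{filtration}--\ref{normsection}, $F$ is a finite extension of $\Q_p$ with uniformizer $\pi$ and normalized valuation $v$, and $A$ is any abelian scheme over $\cO_F$.

\subsection{A filtration on $K_2(F;A)/p$}\label{filtration}

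For $F'/F$ finite unramified and $i\geq0$, let $A^{(i)}(F')$ be the kernel of $A(\cO_{F'})\to A(\cO_{F'}/\pi^i)$. Let $\Fil^m\subset K_2(F;A)/p$ be generated by the symbols
\[
\{x,y\}_{F'/F},\qquad x\in A^{(i)}(F'),\quad y\in A^{(j)}(F'),\quad i,j\geq1,\quad i+j\geq m,
\]
with $F'/F$ unramified.

\begin{lemma}\label{basic}
\begin{enumerate}
\item $\Fil^m=0$ for large $m$.
\item If $x\in A^{(i)}(F')$ and $y\in A^{(j)}(F')$ with $i,j\geq0$, then $\{x,y\}_{F'/F}$ lies in $\Fil^{\max(i,1)+\max(j,1)}$.
\item In the definition of $\Fil^m$, one may require $F'$ to contain any given finite unramified extension of $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
The formal logarithm shows that $A^{(i)}(F')\subset pA(F')$ for large $i$, uniformly in $F'$. This gives (1). In an unramified extension the norm is surjective on each $A^{(j)}$, by Lang's theorem and surjectivity of the trace. The projection formula then gives (3).

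For (2), suppose $i=0$. Over some unramified $F''/F'$ we have $x\in pA(F'')+A^{(1)}(F'')$, and $y$ is a norm from $A^{(j)}(F'')$. So we may replace $i$ by $1$. The same applies to $j$.
\end{proof}

A \emph{chart} over $F'$ consists of a smooth projective curve $\cC_1/\cO_{F'}$ with geometrically connected fibres, a section $o$, a morphism $a:\cC_1\to A$ with $a(o)=0$, and a finite map $f:\cC_1\to\mathbb P^1$. We require $f^{-1}(0)$ to be a disjoint union of sections, one of which is $o$. For $v(s)>0$, let $a(s)$ be the image in $A$ of the unique point reducing to $o$ at which $f=s$.

There are finitely many charts, over some finite unramified $F_1/F$, whose tangent vectors at $o$ span the Lie algebra of the special fibre of $A$. Indeed, take general complete intersection curves through the origin of the geometric special fibre, and lift their equations so that they vanish on the zero section. Then choose $f$ by Bertini's theorem. We fix these charts. For $F'\supset F_1$ unramified, the points $a(s)$ with $v(s)=i\geq1$ generate $A^{(i)}(F')/A^{(i+1)}(F')$.

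The next lemma says that to leading order $\{a(s),b(t)\}$ behaves like the form $st\,d\log s$. This is analogous to the description of Milnor $K$-groups in \cite{BK86}.

\begin{lemma}\label{node}
Let $(\cC_1,o_1,a,f)$ and $(\cC_2,o_2,b,g)$ be charts over an unramified extension $F'/F$, and let $q\in F'$ have valuation $m$. Let $L/F'$ be totally ramified, possibly trivial. Suppose that $s\in F'$ and $\tilde s\in L$ have valuations strictly between $0$ and $m$, and that $v(N_{L/F'}\tilde s)=v(s)$. Then
\[
\{a(\tilde s),b(q/\tilde s)\}_{L/F}\equiv\{a(s),b(q/s)\}_{F'/F}\pmod{\Fil^{m+1}}.
\]
\end{lemma}
\begin{proof}
Let $\cC\subset\cC_1\times\cC_2$ be the relative curve $fg=q$. Modulo $q$ it is the union of the \emph{lines} $\cC_1\times t$ for $t\in g^{-1}(0)$, and $t'\times\cC_2$ for $t'\in f^{-1}(0)$. It is smooth away from the crossing points of its special fibre, where its completed local rings are $\cO_{F'}[[f,g]]/(fg-q)$. In particular it is normal, with smooth generic fibre.

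Let $z\in\cC(F')$ and $\tilde z\in\cC(L)$ be the points with $f=s$ and $f=\tilde s$ that reduce to the crossing $c=(o_1,o_2)$. Let $D$ be the closure of the divisor $N_{L/F'}[\tilde z]-[z]$. The function
\[
h=N_{L/F'}(f-\tilde s)/(f-s)
\]
is a unit at the generic points of both components through $c$. On $g=0$ it reduces to a power of $f$. On $f=0$ the function $f$ has valuation $m$, so $h$ reduces to $\pm N_{L/F'}(\tilde s)/s$. Thus $h$ is a local equation of $D$ at $c$. So $D$ is a Cartier divisor meeting the special fibre only at $c$.

An unramified extension of $F'$ of degree prime to $p$ multiplies both sides of the congruence by a unit. After such an extension, Bertini's theorem gives $D\sim D'$, where $D'$ avoids the crossings and its components are \'etale over $\cO_{F'}$. By Weil reciprocity, it suffices to show that $\sum_{y}n_y\{a(y),b(y)\}$ lies in $\Fil^{m+1}$, where $D'=\sum n_y[y]$. Here $a$ and $b$ are composed with the two projections.

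Let $D'_t$ be the part of $D'$ reducing to the line $\cC_1\times t$. For $y$ in $D'_t$ we have $b(y)-b(t)\in A^{(m)}$. By Lemma \ref{basic}(2) and the projection formula, $D'_t$ contributes
\[
\{x_t,b(t)\}_{F'/F}\bmod\Fil^{m+1},\qquad x_t=\sum_{y\in D'_t}n_yN_{F'(y)/F'}a(y).
\]
This is zero if $t=o_2$. If $t\neq o_2$, the line misses $D$, so $\cO(D')$ is trivial on $(\cC_1\times t)\otimes\cO_{F'}/q$. The projection of $D'_t$ to $\cC_1$ therefore defines a point of $\mathrm{Pic}^0_{\cC_1}(\cO_{F'})$ that is zero modulo $q$. Its image $x_t$ lies in $A^{(m)}(F')$, and the contribution is in $\Fil^{m+1}$ by Lemma \ref{basic}(2). The lines $t'\times\cC_2$ are handled symmetrically.
\end{proof}

\subsection{Norm maps}\label{normsection}

\begin{theorem}\label{norms}
For every finite extension $L/F$, the norm map $K_2(L;A)/p\to K_2(F;A)/p$ is surjective.
\end{theorem}
\begin{proof}
Let $I$ be its image. Enlarge $F_1$ to contain the maximal unramified subextension of $L/F$. The quotient $\Fil^m/\Fil^{m+1}$ is generated by symbols $\{a(s),b(q/s)\}_{F'/F}$ with $F'\supset F_1$ and $0<v(s)<v(q)=m$. Since $LF'/F'$ is totally ramified, some $\tilde s\in LF'$ has norm of valuation $v(s)$. Lemma \ref{node} gives $\Fil^m\subset I+\Fil^{m+1}$.

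By Lemma \ref{basic}, every symbol $\{x,y\}_{F/F}$ now lies in $I$. For a symbol over an arbitrary finite extension $F''/F$, apply this to $LF''/F''$ and take the norm to $F$.
\end{proof}

\begin{corollary}\label{higher}
$K_r(F;A)/p=0$ for $r\geq3$.
\end{corollary}
\begin{proof}
Given $\{x_1,\dots,x_r\}_{F''/F}$, choose $L/F''$ with $x_3\in pA(L)$. Modulo $p$, the symbol $\{x_1,x_2\}_{F''/F''}$ is a norm from $L$. So the given symbol is congruent to a sum of symbols over extensions of $L$ with third entry $x_3$. These are divisible by $p$.
\end{proof}

\begin{corollary}\label{tangent}
Let $\mathfrak a$ be the Lie algebra of the geometric special fibre of $A$. An idempotent of $(\End A\otimes\End A)/p$ that kills $\mathfrak a\otimes_{\overline\F_p}\mathfrak a$ kills $K_2(F;A)/p$.
\end{corollary}
\begin{proof}
Fix $i,j\geq1$ and an unramified $F'\supset F_1$ with residue field $\kappa$. Identify $A^{(i)}/A^{(i+1)}$ and $A^{(j)}/A^{(j+1)}$ with $\Lie A_\kappa$. The symbol gives a biadditive map
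\[
\Lie A_\kappa\times\Lie A_\kappa\to\Fil^{i+j}/\Fil^{i+j+1},
\]
compatible with endomorphisms. Lemma \ref{node} with $L=F'$ gives $\{a(us),b(t)\}\equiv\{a(s),b(ut)\}$ for units $u$. So this map factors through the tensor product over $\kappa$. The idempotent thus kills each graded piece, hence $\Fil^2$, hence all symbols $\{x,y\}_{F/F}$. Now apply the same argument over each finite extension of $F$.
\end{proof}

\subsection{Local conditions in the CM case}\label{CM}

Call $A$ \emph{standard} if $A(\mathbb C)=\mathbb C^\Phi/\Phi(\cO_K)$ and $\End(A_{\mathbb C})=\cO_K$, where $K$ is a product of CM fields unramified at $p$ and $\Phi$ is a CM type. If $p$ is unramified for a CM abelian variety, then over $\Qbar$ that variety is prime-to-$p$ isogenous to a product of simple factors of a standard one, with repetitions allowed.

From here to the end of Section \ref{global}, $A$ is standard. Conjugation of coordinates gives a model of $A$ over $\Qbar\cap\mathbb R$, on which $\tau\alpha=\bar\alpha\tau$ for $\alpha\in\cO_K$. A Riemann form $\operatorname{Tr}(\xi x\bar y)$, with $\xi$ a unit at $p$, gives a polarization of degree prime to $p$.

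Fix a finite field $\F$ that splits $\cO_K/p$, with $|\F|>\max(3,2\dim A)$. Put $d=|\F|-1$ and $\Sigma=\Hom(\cO_K,\F)$, the set of ring homomorphisms. Choose an eigenbasis $(e_\sigma)_{\sigma\in\Sigma}$ of $A[p]\otimes\F$ with $\tau e_\sigma=e_{\bar\sigma}$.

\begin{definition}
A number field $k$ is \emph{adapted} if:
\begin{enumerate}
\item $\tau k=k$, and $A$ is defined over $k^+$;
\item $\mu_{dp^2}$, $A[p]$ and all endomorphisms of $A$ are rational over $k$;
\item $A$ has good reduction at every place of $k$;
\item every place of $k^+$ above $p$ splits in $k$.
\end{enumerate}
A \emph{real extension} of a $\tau$-stable field $k$ is a field $kk'$ with $k^+\subset k'\subset\mathbb R$.
\end{definition}

By weak approximation and Krasner's lemma, one can choose $k'$ so that its completions above finitely many places of $k^+$ form prescribed \'etale algebras of a common degree. Imposing total ramification at one further place makes $k'$ linearly disjoint from any given finite extension. In particular, every number field is contained in an adapted one. Real extensions of adapted fields are adapted.

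Let $k$ be adapted and let $v\mid p$. Define subspaces $U_{\sigma,v}\subset H^1(k_v,\F)$ by identifying, via the Kummer map,
\[
A(k_v)\otimes\F=\bigoplus_{\sigma\in\Sigma}U_{\sigma,v}\,e_\sigma.
\]
A fixed primitive $p$-th root of unity in $k$ gives perfect $\F$-valued pairings $\inv_v(u\cup u')$ on $H^1(k_v,\F)$. Tate duality and conjugation give
\begin{equation}\label{dual}
U_{\bar\sigma,v}=U_{\sigma,v}^\perp=\tau U_{\sigma,\tau v}.
\end{equation}

\begin{lemma}\label{hermitian}
The $(\sigma,\bar\sigma)$-eigenspace of $K_2(k_v;A)\otimes\F$ is zero for every $\sigma$.
\end{lemma}
\begin{proof}
Since $p$ is unramified in $K$, the characters of $\cO_K$ on $\mathfrak a$ include no conjugate pair. Apply Corollary \ref{tangent} to the idempotent of $(\cO_K\otimes\cO_K)/p$ supported on the pairs $(\sigma,\bar\sigma)$.
\end{proof}

\begin{lemma}\label{rigid}
If $U_{\rho,v}\subset U_{\sigma,v}$ for all $v\mid p$, then $\rho=\sigma$.
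\end{lemma}
\begin{proof}
By \eqref{dual}, $\dim U_{\sigma,v}+\dim U_{\sigma,\tau v}$ does not depend on $\sigma$. So all the inclusions are equalities.

We use three facts about a finite flat commutative group scheme $\cG$ of order $n$ over $\cO_v$ \cite{MRo}, \cite[III, \S1]{Milne}. Its flat cohomology $H^2(\cO_v,\cG)$ vanishes, $H^1(\cO_v,\cG)$ injects into $H^1(k_v,\cG)$, and
\[
\bigl(|H^1(\cO_v,\cG)|/|H^0(\cO_v,\cG)|\bigr)^n=[\cO_v:\operatorname{disc}\cG].
\]
Let $\cG_\sigma$ be the $\sigma$-component of the group scheme $A[p]\otimes_{\F_p}\F$ over $\cO_v$. Its generic fibre is the constant group $\F$, and its $H^1$ is $U_{\sigma,v}$. Let $\cG$ be the quotient of $\cG_\sigma\times\cG_\rho$ by the closure of the antidiagonal. Then $H^1(\cO_v,\cG)=U_{\sigma,v}+U_{\rho,v}=U_{\sigma,v}$, so the three group schemes have the same discriminant. The maps $\cG_\sigma\to\cG\leftarrow\cG_\rho$ are generically isomorphisms. They are therefore isomorphisms, compatible with $\F$.

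Fix a reduction map $\overline\Z\to\overline\F$ and use it to identify $\Sigma$ with $\Hom(K,\Qbar)$. Composing it with $g\in G_\Q$ gives a geometric special fibre of $A$ at some $v\mid p$, with Lie type $g\Phi$. The inclusion $\F\subset\overline\F$ occurs in the Lie algebra of the corresponding fibre of $\cG_\sigma$ exactly when $\sigma\in g\Phi$. Thus $\sigma$ and $\rho$ belong to the same conjugates of $\Phi$. They then define the same character of the Mumford--Tate torus. The commutant of this torus is $K$, so $\sigma=\rho$.
\end{proof}

\section{Global symbols from anticyclotomic twists}\label{global}

\begin{definition}
Let $A$ be any abelian variety with good reduction everywhere over $k$. A \emph{reciprocity law} over $k$ is a homomorphism of finite order
\[
\ell=(\ell_v):\bigoplus_{v\mid p}K_2(k_v;A)\longrightarrow\Q_p/\Z_p
\]
that vanishes on the image of $K_2(k;A)$.
\end{definition}

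Each $\phi\in\cB^{G_k}$ defines a law $\ell_\phi$. For $k'/k$ finite, composing $\ell$ with the local norms gives a law $\ell_{k'}$ over $k'$.

We return to standard $A$ and adapted $k$, and assume that $\Sha(A/L)\{p\}$ is finite for all finite $L/k$. This section proves the following statement, in which $\ell$ is extended $\F$-linearly.

\begin{theorem}\label{modp}
Let $\ell$ be a reciprocity law killed by $p$. For $\sigma\neq\rho$ in $\Sigma$ there is a constant $c\in\F$, independent of $v$, such that
\[
\ell_v\{ue_\sigma,u'e_{\bar\rho}\}_{k_v/k_v}=c\,\inv_v(u\cup u')
\]
for all $v\mid p$, $u\in U_{\sigma,v}$ and $u'\in U_{\bar\rho,v}$.
\end{theorem}

\subsection{Twists and their Selmer groups}

Let $S$ be the set of places above $p$. Choose decomposition groups $G_v$ with $G_{\tau v}=\tau G_v\tau$ for $v\in S$. Let $\eta:G_k\to\F^\times$ be a surjective character, trivial on these groups, with $\eta^\tau=\eta^{-1}$. For example, take $\nu/\nu^\tau$, where $\nu$ is a Kummer character of order $d$ that is split at $S$, totally ramified at some place, and unramified at its conjugate.

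Put $W=\F(\eta)$ and $\overline W=\F(\eta^{-1})$. These are simple $\F_p[G_k]$-modules with endomorphism field $\F$, and they are Cartier dual to each other. They are not isomorphic, because $-1$ is not a power of $p$ modulo $d$.

\begin{lemma}\label{independent}
If $z_1,\dots,z_n\in H^1(k,W)$ are linearly independent over $\F$, then $h\mapsto(z_i(h),z_i^\tau(h))_i$ maps $\ker\eta$ onto $W^n\oplus\overline W^n$.
\end{lemma}
\begin{proof}
The image is a submodule. If it were proper, there would be a non-trivial $\F$-linear relation on $\ker\eta$, either among the $z_i$ or among the $z_i^\tau$. But restriction to $\ker\eta$ is injective, since $p\nmid d$.
\end{proof}

Call a place \emph{active} if $\eta$ is trivial on its decomposition group, and \emph{silent} otherwise. At a silent place $H^1(k_v,W)=0$. We use the following form of Poitou--Tate duality.

\begin{lemma}\label{PT}
Let $S'\supset S$ be a finite set of active places. Let $\cE$ be a finite $\Z/p^2[G_k]$-module unramified at the other active places, with Cartier dual $\cE^\vee$. Suppose that a family in $\bigoplus_{v\in S'}H^1(k_v,\cE)$ is orthogonal to every class in $H^1(k,\cE^\vee)$ that vanishes at all silent places. Then the family comes from a global class unramified at all active places outside $S'$.
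\end{lemma}
\begin{proof}
Let $Z$ be a finite set of silent places containing those where $\cE$ ramifies. Consider the classes in $H^1(k,\cE^\vee)$ that vanish on $Z$ and are unramified outside $S'\cup Z$. They form a finite group, which decreases as $Z$ grows. For large $Z$ they vanish at all silent places. Apply Poitou--Tate duality with no condition imposed at $Z$.
\end{proof}

An \emph{auxiliary place} is an active place $q\notin S$ that is inert over $k^+$. Since $\tau$ inverts $\mu_{p^2}$, the group $H^1(k_q,\Z/p^2)$ splits under conjugation into two eigenspaces, each free of rank one. The plus eigenspace is the unramified one. The same holds for $H^1(k_q,\F)$.

For a finite set $Q$ of auxiliary places, let $\Sel_\sigma(Q)\subset H^1(k,W)$ consist of the classes that lie in $U_{\sigma,v}$ for $v\in S$, lie in $H^1(k_q,\F)^-$ for $q\in Q$, and are unramified at all other active places.

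A \emph{$Q$-twist} is a homomorphism $\chi:G_k\to\Z/p^2$ with $\chi^\tau=-\chi$ that is zero on $G_v$ for $v\in S$, surjective on inertia at each $q\in Q$, and unramified at all other active places. Such characters exist. Indeed, a character vanishing at all silent places is zero by Chebotarev's theorem. So Lemma \ref{PT} gives a character $\chi'$ that is zero at $S$ and generates the minus eigenspace at each $q\in Q$, and we take $\chi'-\chi'^\tau$.

Let $R=\Z_p[\mu_{dp^2}]$, with residue field $\F$. Let $\zeta\in R$ have order $p^2$, and put $\varpi=\zeta-1$. Using the Teichm\"uller lift $[\eta]$, set
\[
\theta=[\eta]\zeta^\chi,\qquad T_\sigma(\chi)=(T_pA\otimes R)_\sigma\otimes\theta.
\]
This module is free of rank one over $R$. Modulo $\varpi^2$, an element $g$ acts by $\eta(g)(1+\chi(g)\varpi)$. Let $\mathcal S_\sigma(\chi)$ be the Bloch--Kato Selmer group \cite{BK90} of $T_\sigma(\chi)\otimes\Q_p/\Z_p$. Since $W^{G_k}=0$, we can regard $\mathcal S_\sigma(\chi)[\varpi^i]$ as a subgroup of $H^1(k,T_\sigma(\chi)/\varpi^i)$.

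\begin{lemma}\label{selmer}
Let $\chi$ be a $Q$-twist.
\begin{enumerate}
\item $\mathcal S_\sigma(\chi)[\varpi]=\Sel_\sigma(Q)$.
\item If $\dim\Sel_\sigma(Q)=1$, then $\mathcal S_\sigma(\chi)$ is divisible.
\item Let $q\notin Q$ be auxiliary. If localization at $q$ is non-zero on $\Sel_\sigma(Q)$, then $\Sel_\sigma(Q\cup\{q\})$ is its kernel. Otherwise $\Sel_\sigma(Q\cup\{q\})$ contains $\Sel_\sigma(Q)$ with codimension one.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $T=T_\sigma(\chi)$ and $V=T[1/p]$.

(1) At $S$ the twist is trivial, and the Bloch--Kato condition is the Kummer condition. For $v\nmid p$ we have $H^1(k_v,V)=0$, so the condition on $W$ is the image of $H^0(k_v,V/T)$ under the connecting map. At an active place outside $Q$ this is the unramified line. At $q\in Q$ we have $H^0(k_q,V/T)=W$, and the image is spanned by $\chi\bmod p$. This is the minus line.

(2) The rank two representation $\Ind_k^{k^+}T$ has cyclotomic determinant. On $G_k$ this follows from the Weil pairing and $\theta\theta^\tau=1$, and on $\tau$ both characters equal $-1$. So it carries a perfect alternating pairing into $\Z_p(1)$ for which $R$ is self-adjoint. By Shapiro's lemma and Flach's form of the Cassels--Tate pairing \cite{Flach}, the quotient of $\mathcal S_\sigma(\chi)$ by its divisible part has a perfect skew-symmetric pairing, again with $R$ self-adjoint. As $p$ is odd, this quotient is a sum of two isomorphic $R$-modules. Its $\varpi$-torsion has dimension at most one, so it is zero.

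(3) The alternating form on $\Ind W$ gives symmetric local pairings on $H^1$, for which the Bloch--Kato conditions are self-dual. By (1), applied to $Q$ and to $Q\cup\{q\}$, the plus and minus lines of the plane $H^1(k_q,\F)$ are isotropic. They are its only isotropic lines. By global duality, the Selmer group with the condition at $q$ removed has an isotropic line as its image at $q$. The two possibilities give the two cases.
\end{proof}

\subsection{Selmer groups with prescribed generators}

\begin{proposition}\label{generators}
There is a real extension $k'/k$, completely split above $p$, over which we can choose $\eta$, a non-empty set $Q$ and classes $x_\sigma\in H^1(k',W)$ as follows.
\begin{enumerate}
\item For every place $v\mid p$ of $k$, every $\sigma$ and every $u\in U_{\sigma,v}$, there is a place $w\mid v$ with $x_{\sigma,w}\in\F^\times u$ and $x_{\rho,w}=0$ for all $\rho\neq\sigma$.
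\item The $x_\sigma$ are linearly independent and vanish at $Q$.
\item $\Sel_\sigma(Q)=\F x_\sigma$ for every $\sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
All extensions in this proof are real and completely split above $p$.

\emph{Step 1: the classes.} First pass to an extension of degree at least $\sum_\sigma|U_{\sigma,v}|$ for every $v$, and choose $\eta$. Choose $2^{|\Sigma|}+1$ quadratic characters $\kappa_j$ that define real extensions split above $p$ and are independent on $\ker\eta$. Put $\eta_j=\eta\kappa_j$.

A class in $H^1(\F(\eta_j^{-1}))$ that is locally zero outside $S$ is zero, by Chebotarev's theorem and $p\nmid d$. By duality, classes in $H^1(\F(\eta_j))$ can be prescribed arbitrarily at $S$. For each $j$, choose classes $x_\sigma^{(j)}$ that satisfy (1) and lie in $U_{\sigma,w}$ for all $w\in S$. Make a further extension that trivializes them locally at the finitely many places outside $S$ where they ramify. Take it linearly disjoint from the field cut out by $\eta$ and the $\kappa_j$. Now $x_\sigma^{(j)}$ lies in the group $\Sel_\sigma(\emptyset)$ for $\eta_j$.

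\emph{Step 2: parity.} By the pigeonhole principle, two of the characters, say $\eta_i$ and $\eta_j$, give the same vector $(\dim\Sel_\sigma(\emptyset)\bmod2)_\sigma$. Pass to the quadratic extension defined by $\kappa_i\kappa_j$, and call it $k'$. Rename $\eta_i$ as $\eta$ and $x_\sigma^{(i)}$ as $x_\sigma$. Over $k'$, the group $\Sel_\sigma(\emptyset)$ is the direct sum of the previous groups for $\eta_i$ and $\eta_j$. So its dimension is even for every $\sigma$.

Suppose that $\sum c_\rho x_\rho$ lies in $U_{\sigma,w}$ for all $w\in S$, and that $c_\rho\neq0$. Property (1) gives $U_{\rho,v}\subset U_{\sigma,v}$ for all $v$, so $\rho=\sigma$ by Lemma \ref{rigid}. It follows that the $x_\rho$ are independent, and that their span $H$ meets any $\Sel_\sigma(Q)$ inside $\F x_\sigma$.

\emph{Step 3: the set $Q$.} Starting from $Q=\emptyset$, we add places at which all $x_\sigma$ vanish. Let $H'=\sum_\sigma\Sel_\sigma(Q)$. As $|\F|>|\Sigma|$, there is a linear form on $H'$ that vanishes on $H$ and is non-zero on each $\Sel_\sigma(Q)$ of dimension greater than one. By Lemma \ref{independent}, it has the form
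\[
z\mapsto z(h)+z^\tau(h)=z((\tau h)^2)
\]
for some $h\in\ker\eta$. Choose a place of $k'^+$ with Frobenius $\tau h$ in a sufficiently large finite Galois extension. The place $q$ above it is auxiliary, and localization at $q$ is this linear form.

By Lemma \ref{selmer}(3), adding $q$ lowers by one every dimension greater than one, and changes every dimension one into two. So the dimensions always have a common parity. Their maximum decreases if it is at least three. If it is two, then all dimensions are two, and all become one. The process thus ends with (3), after at least one step.
\end{proof}

It suffices to prove Theorem \ref{modp} using $\ell_{k'}$, since the completions above $p$ have not changed. We now write $k$ for $k'$, and fix cocycles representing the $x_\sigma$.

\subsection{Varying the twist to first order}

Let $\chi$ be a $Q$-twist. A \emph{lift} of $x_\sigma$ for $\chi$ is a cochain $y:G_k\to W$ such that $x_\sigma+\varpi y$ represents a class in $\mathcal S_\sigma(\chi)[\varpi^2]$. Lifts exist by Lemma \ref{selmer}(2). The cocycle condition is
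\begin{equation}\label{cocycle}
y(gh)=y(g)+g\,y(h)+\chi(g)\,g\,x_\sigma(h),
\end{equation}
which is linear in the pair $(\chi,y)$. At $v\in S$ the local condition is $y|_{G_v}\in U_{\sigma,v}$. At an active place outside $S\cup Q$ it is that $y$ vanishes on inertia. There is no condition at a silent place.

Put $U_\sigma=\bigoplus_{v\in S}U_{\sigma,v}$, and write $\langle u,u'\rangle=\sum_{v\in S}\inv_v(u_v\cup u'_v)$. By restriction to the groups $G_v$, we view $x_\rho$ and its lifts as elements of $U_\rho$. Their conjugates under $\tau$ lie in $U_{\bar\rho}$.

\begin{proposition}\label{variation}
Let $(y_\rho)$ be lifts of $(x_\rho)$ for a $Q$-twist $\chi$. Fix $\sigma$, and let $u\in U_\sigma$ satisfy $\langle u,x_\rho^\tau\rangle=0$ for all $\rho$. Then there are lifts $(y'_\rho)$ for another $Q$-twist, and constants $\mu_v\in\F_p$ with $\mu_{\tau v}=-\mu_v$, such that on $G_v$, for each $v\in S$,
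\[
y'_\sigma=y_\sigma+\mu_vx_\sigma+u_v,\qquad y'_\rho=y_\rho+\mu_vx_\rho\quad(\rho\neq\sigma).
\]
\end{proposition}
\begin{proof}
Let $M=W^\Sigma\oplus\overline W^\Sigma$, and let $\xi=(x_\rho,x_\rho^\tau)_\rho$, a cocycle with values in $M$. Define $\cE=M\oplus(\Z/p^2)e$, with $ge=e+\xi(g)$. For $v\in S$, let $\tilde u_v\in H^1(k_v,M)$ be $u_v$ placed in the $\sigma$-th copy of $W$. We claim that there is a class in $H^1(k,\cE)$ that equals the image of $-\tilde u_v$ at $S$, is zero at $Q$, and is unramified at the other active places.

To apply Lemma \ref{PT}, let $c$ be a cocycle in $\cE^\vee$ whose class vanishes at all silent places. By Chebotarev's theorem, $c(g)\in(g-1)\cE^\vee$ whenever $\eta(g)\neq1$. Fix such a $g$. Since $g-1$ is invertible on $M$, there is a $g$-fixed vector $e_g\in e+M$. If $h$ acts trivially on $\cE$, then $c(h)=c(hg)-c(g)$ lies in $(g-1)\cE^\vee$, so it kills $e_g$.

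These values $c(h)$ form a submodule of $\cE^\vee$. They therefore kill the submodule generated by $e_g$. This submodule is all of $\cE$, since $\xi(\ker\eta)=M$ by Lemma \ref{independent}. Hence $c$ vanishes on the kernel of $\xi|_{\ker\eta}$.

It follows that the image of $c$ in $H^1(k,M^\vee)$ is $f_*\xi$ for some $f\in\Hom_{G_k}(M,M^\vee)$. Identify the dual of the $\sigma$-th copy of $W$ with $\overline W$ by the trace. The corresponding component of $f_*\xi$ is an $\F$-linear combination of the $x_\rho^\tau$. It is orthogonal to $u$ by hypothesis, and the claim follows.

Represent the resulting class by a cocycle $g\mapsto m(g)+\psi(g)e$. Then $\psi$ is a character, and $z=\psi\xi-m$ satisfies
\[
z(gh)=z(g)+g\,z(h)+\psi(g)\,g\,\xi(h).
\]
On $G_v$ for $v\in S$, we have $\psi=0$ and $z=\tilde u_v+\lambda_v\xi$ for some $\lambda_v\in\F_p$. The last term accounts for a local coboundary. Both $\psi$ and $z$ vanish on all decomposition groups above $Q$, since these act trivially on $\cE$. They also vanish on inertia at the remaining active places.

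Write $z=(z_\rho,\tilde z_\rho)_\rho$. The pair $(\psi-\psi^\tau,\ z_\rho-\tilde z_\rho^\tau)$ satisfies \eqref{cocycle} for $x_\rho$. Thus $y'_\rho=y_\rho+z_\rho-\tilde z_\rho^\tau$ is a lift for the $Q$-twist $\chi+\psi-\psi^\tau$. The stated formulas hold with $\mu_v=\lambda_v-\lambda_{\tau v}$.
\end{proof}

\subsection{Application to reciprocity laws}

For $u\in U_\sigma$ and $u'\in U_{\bar\rho}$, put $b_{\sigma\rho}(u,u')=\sum_{v\in S}\ell_v\{u_ve_\sigma,u'_ve_{\bar\rho}\}_{k_v/k_v}$. The next lemma is the only place in this section where finiteness of $\Sha$ is used.

\begin{lemma}\label{relation}
If $y_\sigma$ and $y_\rho$ are lifts for the same $Q$-twist, then
\[
b_{\sigma\rho}(y_\sigma,x_\rho^\tau)+b_{\sigma\rho}(x_\sigma,y_\rho^\tau)=0.
\]
\end{lemma}
\begin{proof}
Let $L/k$ be the cyclic extension of degree $dp^2$ cut out by $\theta$. It is stable under $\tau$ and completely split above $p$. By Lemma \ref{selmer}(2), the class $x_\sigma+\varpi y_\sigma$ lifts to $H^1_f(k,T_\sigma(\chi))$. Finiteness of $\Sha(A/L)\{p\}$ gives $H^1_f(L,T_pA)=A(L)\otimes\Z_p$. So restriction to $L$ yields
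\[
P_\sigma\in A(L)\otimes R,\qquad gP_\sigma=\theta(g)^{-1}P_\sigma.
\]
At the place above $v$ determined by $G_v$, its Kummer class modulo $\varpi^2$ is $(x_\sigma+\varpi y_\sigma)e_\sigma$. Likewise $P'=\tau P_\rho$ satisfies $gP'=\theta(g)P'$, and has local classes $(x_\rho^\tau+\varpi y_\rho^\tau)e_{\bar\rho}$.

We keep the coefficients of the two arguments separate, and extend $\ell_v\{\ ,\ \}$ to a pairing with values in
\[
R/p\otimes_\F R/p=\F[X,Y]/(X^{p^2-p},Y^{p^2-p}),\qquad X=\varpi\otimes1,\quad Y=1\otimes\varpi.
\]
The sum of the values of $\{P_\sigma,P'\}$ at the chosen places is
\[
\beta=b_{\sigma\rho}(x_\sigma,x_\rho^\tau)+b_{\sigma\rho}(y_\sigma,x_\rho^\tau)X+b_{\sigma\rho}(x_\sigma,y_\rho^\tau)Y+\text{terms of higher degree}.
\]
Since $\ell$ kills global symbols, the sum over all places of $L$ above $p$ is zero. This says that
\[
0=\sum_{g\in\Gal(L/k)}\bigl(\theta(g)^{-1}\otimes\theta(g)\bigr)\beta
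=d\sum_{i=0}^{p^2-1}\Bigl(\frac{1+Y}{1+X}\Bigr)^i\beta
=d\Bigl(\frac{Y-X}{1+X}\Bigr)^{p^2-1}\beta.
\]
So $\beta$ is killed by $(Y-X)^{p^2-1}=\sum_{i+j=p^2-1}X^iY^j$. The monomial $X^{p+1}Y^{p^2-p-1}$ is non-zero because $p\geq3$. Its coefficient in the product is the expression in the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{modp}]
Let $\sigma\neq\rho$, and let $u\in U_\sigma$ be orthogonal to all $x_{\rho'}^\tau$. Apply Lemma \ref{relation} to both families of lifts in Proposition \ref{variation}, and subtract. The terms involving $\mu_v$ cancel, because $\mu_v+\mu_{\tau v}=0$. What remains is $b_{\sigma\rho}(u,x_\rho^\tau)=0$. By linear algebra there are constants $c_{\rho'}$ such that
\[
b_{\sigma\rho}(u,x_\rho^\tau)=\sum_{\rho'}c_{\rho'}\langle u,x_{\rho'}^\tau\rangle\qquad\text{for all }u\in U_\sigma.
\]
Let $v\mid p$ be a place of the original field, and let $u'\in U_{\bar\rho,v}$. By Proposition \ref{generators}(1) and \eqref{dual}, there is a place above $v$ at which $x_\rho^\tau\in\F^\times u'$ and all other $x_{\rho'}^\tau$ vanish. Taking $u$ supported at that place gives the theorem, with $c=c_\rho$.
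\end{proof}

\section{The local-to-global principle}\label{end}

Now let $A/k$ be any CM abelian variety for which $p$ is unramified. Over a large field, it is prime-to-$p$ isogenous to a product of factors of a standard variety. So an open subgroup of $G_k$ acts on $T_pA\otimes R$ diagonally, through the characters $\psi_\sigma$ of that standard variety. By Faltings' theorem these are distinct on every open subgroup, and $\psi_\sigma\psi_{\bar\sigma}$ is the cyclotomic character. Hence
\[
\Hom(T_pA\otimes T_pA,\Z_p(1))=\Lambda^0\oplus\Lambda^1,
\]
where $\Lambda^0$ collects the components $(\sigma,\bar\sigma)$ and $\Lambda^1$ the others. Here $\Lambda^0$ is the set of vectors with open stabilizer, and $\Lambda^1$ is its only complement stable under an open subgroup. So both are $G_k$-stable. Put $\cB^1=\Lambda^1\otimes\Q_p/\Z_p\subset\cB$. This group is divisible, and $(\cB^1)^{G_k}$ is finite.

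\begin{theorem}\label{laws}
Suppose that $A$ has good reduction everywhere over $k$, and that $\Sha(A/L)\{p\}$ is finite for all finite $L/k$. Then $\phi\mapsto\ell_\phi$ is an isomorphism from $(\cB^1)^{G_k}$ to the group of reciprocity laws over $k$.
\end{theorem}
\begin{proof}
First let $A$ be standard and $k$ adapted. By Lemma \ref{rigid} and \eqref{dual}, $U_\sigma$ and $U_{\bar\rho}$ are not orthogonal when $\sigma\neq\rho$. Decomposing into eigenspaces shows that $\phi\mapsto\ell_\phi$ is injective on $\cB^1[p]$, and hence on $(\cB^1)^{G_k}$.

Let $\ell$ be a law killed by $p$. Theorem \ref{modp} and Lemma \ref{hermitian} give an element of $\cB^1[p]\otimes\F$ that agrees with $\ell$ on all symbols $\{x,y\}_{k_v/k_v}$. Applying an $\F_p$-linear retraction $\F\to\F_p$ gives such an element in $\cB^1[p]$.

We claim that $\ell=\ell_\phi$ on all symbols for some $\phi\in\cB^1[p]$. Otherwise, for each of the finitely many $\phi$, choose a symbol over a finite extension $F_\phi/k_{v_\phi}$ on which $\ell$ and $\ell_\phi$ differ. There is a real extension $k'$ having each $F_\phi$ as a completion above $v_\phi$. The previous paragraph, applied to $\ell_{k'}$, gives a contradiction.

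Return to general $A$ and $k$. Over a sufficiently large adapted field, both laws and elements of $\cB^1$ split into components indexed by pairs of simple factors, and the standard case applies to each component. Thus $\phi\mapsto\ell_\phi$ is injective over every finite extension of $k$, and every law killed by $p$ becomes some $\ell_\phi$ over a finite extension.

The last statement extends to all laws by induction on the order. Indeed, suppose that $p\ell$ becomes $\ell_\phi$. Write $\phi=p\phi'$ in $\cB^1$, and enlarge the field so that $\phi'$ is invariant. Then $\ell-\ell_{\phi'}$ is killed by $p$.

Finally, given $\ell$, choose a Galois extension $k'/k$ with $\ell_{k'}=\ell_\phi$. The law $\ell_{k'}$ is invariant under $\Gal(k'/k)$, so $\phi$ is invariant by injectivity. Then $\ell-\ell_\phi$ is a law over $k$ that kills all local norms from $k'$. By Theorem \ref{norms}, these norms are surjective modulo every power of $p$. Hence $\ell=\ell_\phi$.
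\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
At each place, inertia acts on the Tate modules prime to the residue characteristic through the roots of unity of the CM fields \cite[Theorem 6]{ST}. These have order prime to $p$. So $A$ acquires good reduction everywhere over an extension of degree prime to $p$. By Lemma \ref{primetop} we may assume it has good reduction over $k$. For $r\geq3$, the middle term of \eqref{K} then vanishes by Corollary \ref{higher}.

For $r=2$, put $M=\widehat{K_2(k;A)}$ and $P=\prod_{v\mid p}\widehat{K_2(k_v;A)}$. Let $P_0\subset P$ be the annihilator of $(\cB^1)^{G_k}$. It suffices to show that $P_0=\Delta(M)$.

The characters of $P/(\Delta(M)+p^nP)$ are the reciprocity laws killed by $p^n$. So Theorem \ref{laws} gives $P_0\subset\Delta(M)+p^nP$ for all $n$. Choose $c$ such that $p^c$ kills $(\cB^1)^{G_k}$. Then $p^cP\subset P_0$, and taking $n=c+1$ gives
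\[
P_0=\Delta(M)+pP_0.
\]
Iterating this identity proves that $P_0=\Delta(M)$, since $M$ is $p$-adically complete and $P$ is separated.
\end{proof}

\begin{example}
Let $E$ be the curve $y^2=x^3-3440x+77658$, with CM by the ring of integers of $\Q(\sqrt{-43})$. In \cite{Wills}, the complex \eqref{F} for $X=E\times E$ is shown to be exact for $p=11$ over a family of quadratic extensions of one torsion field. Under its finiteness hypothesis, Theorem \ref{elliptic} gives exactness over every number field for every $p\neq2,43$.

This includes the supersingular primes $3$, $5$ and $7$, and the statement there is not vacuous. Over an adapted field $k$, Lemma \ref{rigid} shows that $F^2(X_{k_v})/p\neq0$ for some $v\mid p$. Let $k'/k$ have degree $n$ and be completely split above $p$. Modulo $p$, the middle term of \eqref{F} over $k'$ has dimension at least $n$, while $\cB^1$ has corank two. So $F^2(X_{k'})$ contains at least $n-2$ cycles whose local images are linearly independent modulo $p$.
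\end{example}

\end{document}
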